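# Nearly Tight Bounds for Clique Minors on Treewidth and Rank-Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of deciding whether a graph has a $K_h$ minor, that is, of computing its Hadwiger number. On graphs of treewidth $\mathrm{tw}$, dynamic programming solves it in time $2^{O(\mathrm{tw}^2)}n^{O(1)}$, while earlier lower bounds reach only $2^{\Omega(\mathrm{tw}\log \mathrm{tw})}$ and assume the ETH. We show that the correct exponent is $2$: unless $\mathrm{FPT}=\mathrm{W}[1]$, there is no algorithm running in time $2^{O(\mathrm{tw}^{2-\epsilon})}n^{O(1)}$, for any $\epsilon>0$. The same bound holds for pathwidth and for the parameter $h$. In particular, minor testing has no algorithm with parameter dependence $2^{O(h\log h)}$, under the same assumption.

We also classify the problem by rank-width. It is solvable in polynomial time on graphs of rank-width at most one, and it is NP-complete on graphs of rank-width at most two and clique-width at most four.

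## 1 Introduction

Minor testing is one of the basic problems of algorithmic graph theory, and complete graphs are its most studied patterns. In HADWIGER NUMBER we are given an $n$-vertex graph $G$ and an integer $h$, and we must decide whether $K_h$ is a minor of $G$. The problem is NP-complete [7], but it is FPT when parameterized by $h$, by the theorem of Robertson and Seymour [20]. The dependence on $h$ is poorly understood. An explicit running time, $2^{2^{\mathrm{poly}(h)}}n^2$, was obtained only recently, by Cavallaro, Gorsky, Kreutzer, Thilikos and Wiederrecht [4].

The case of small treewidth has a special role, because the irrelevant vertex method reduces minor testing to it. The dynamic program of Adler, Dorn, Fomin, Sau and Thilikos [1] solves HADWIGER NUMBER in time $2^{O(\mathrm{tw}^2)}n^{O(1)}$. Recording how the branch sets cross a bag takes only $O(\mathrm{tw}\log\mathrm{tw})$ bits. The quadratic term comes from remembering, for each branch set, which of the others it already touches. On the negative side, Fomin, Lokshtanov, Mihajlin, Saurabh and Zehavi [8] showed that an $n^{o(n)}$ algorithm would contradict the Exponential Time Hypothesis (ETH). Under that hypothesis this excludes time $2^{o(w\log w)}n^{O(1)}$ for both $w=\mathrm{tw}$ and $w=h$, and we know of no stronger bound. A quadratic ETH-based bound for treewidth was proved by Muzi, O'Brien, Reidl and Sullivan [15], but for a different problem, that of finding dense shallow topological minors. Moreover, the ETH has now been refuted (see [13] for an account), so lower bounds need another foundation. Molter [14] has recovered several of them from $\mathrm{FPT}\ne\mathrm{W}[1]$.

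Less is known for the width parameters that cover dense graphs. Golovach, Heggernes, van 't Hof and Paul [10] gave a polynomial-time algorithm for cographs, which are the graphs of clique-width at most two, and proved NP-hardness for co-bipartite graphs, whose clique-width is unbounded. To our knowledge, it was open whether the problem is polynomial-time solvable whenever clique-width, or equivalently rank-width, is bounded.

**Contribution:** Our main result is that the quadratic term cannot be avoided, up to a subpolynomial factor. Let $w$ be any one of $\mathrm{tw}(G)$, $\mathrm{pw}(G)$ and $h$. Unless $\mathrm{FPT}=\mathrm{W}[1]$, HADWIGER NUMBER cannot be solved in time $2^{O(w^{2-\epsilon})}n^{O(1)}$, for any $\epsilon>0$. More precisely, our lower bound is within a factor $2^{O(\sqrt{\log w})}$ of $w^2$ in the exponent (Theorem 5). We do not remove this last factor. The bound also applies to finding a subdivision of $K_h$.

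The reduction stores one task in each of $w^{2-o(1)}$ pairs of branch sets. The difficulty is that every branch set then takes part in many tasks, and it may use a connection intended for one of them to complete another. We prevent this with two ingredients. The first is a grid with $p$ rows that must carry $p-1$ disjoint paths from left to right. The remaining space behaves like a single line with $p$ channels, and no other path can switch channels. The second is a Ruzsa–Szemerédi graph [21], which distributes the tasks among the channels so that each can be completed only in its own.

For rank-width we obtain a dichotomy. HADWIGER NUMBER is NP-complete on graphs of rank-width at most two and clique-width at most four (Theorem 9). It is polynomial-time solvable on graphs of rank-width at most one, that is, on distance-hereditary graphs (Theorem 14). The latter extends the polynomial-time result of [10] for cographs.

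**Interval selection.** Our main reduction passes through job interval selection [22]. We show that $O(k^2\log n)$ jobs suffice to express $k$-CLIQUE on $n$ vertices. The selection of one item by nested halving is due to Bodlaender, Thomassé and Yeo [3], who used it for DISJOINT FACTORS. As in [14], the lower bound follows because the new parameter is logarithmic in $n$. Treating this step separately keeps all encoding details out of the argument about minors.

## 2 Definitions and Preliminaries

We write $[n]=\{1,\dots,n\}$, and logarithms are to base two. For parameterized complexity, treewidth ($\mathrm{tw}$) and pathwidth ($\mathrm{pw}$) we refer to [6]. Graphs are finite and simple.

A vertex set is *connected* if it induces a connected subgraph, and its *components* are those of this subgraph. Two disjoint vertex sets *touch* if some edge has one end in each. A *$K_h$-model* is a family of $h$ pairwise disjoint, nonempty, connected sets that pairwise touch. Its members are called *branch sets*. A graph has a $K_h$ minor exactly when it has a $K_h$-model. In particular, a graph containing a subdivision of $K_h$ has a $K_h$ minor.

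The *clique-width* of a graph [5] is the least number of labels needed to build it from labeled single vertices by disjoint unions and the following two operations. $\mathrm{Join}(i,j)$, for $i\ne j$, adds all edges between labels $i$ and $j$. $\mathrm{Rename}(i,j)$ replaces label $i$ by $j$.

A *rank decomposition* of $G$ is a rooted binary tree whose leaves are the vertices of $G$. For a node $t$, let $V_t$ be the set of leaves below $t$. The width of the decomposition is the maximum over $t$ of the $\mathrm{GF}(2)$-rank of the adjacency matrix between $V_t$ and $V(G)\setminus V_t$. The *rank-width* of $G$ is the least possible width [18]. The graphs of rank-width at most one are the distance-hereditary graphs [17]. For every fixed $k$, a decomposition of width at most $k$ can be found in polynomial time if one exists [11].

We use Behrend's construction [2] in the following form. There is a constant $c$ such that, for every $p\ge1$, one can compute in time polynomial in $p$ a set $S_p\subseteq[p]$ with
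$$|S_p|\ge p/2^{c\sqrt{\log p}}$$
in which $s+s'=2s''$ implies $s=s'=s''$.

An instance of INTERVAL SELECTION consists of an integer $L$, written in unary, and $N\ge1$ *jobs*. A job is a possibly empty family of pairwise disjoint intervals of $[L]$. A *solution* selects one interval from every job so that the selected intervals are pairwise disjoint.

## 3 W[1] and Interval Selection

Dynamic programming over sets of jobs solves INTERVAL SELECTION in time $2^N(N+L)^{O(1)}$. We begin by showing that the exponent must be linear in $N$.

**Theorem 1.** *Let $\lambda:\mathbb N\to[1,\infty)$ be computable, nondecreasing and unbounded. If* INTERVAL SELECTION *can be solved in time $2^{O(N/\lambda(N))}(N+L)^{O(1)}$, then $\mathrm{FPT}=\mathrm{W}[1]$.*

*Proof.* We reduce from the W[1]-hard problem MULTICOLORED CLIQUE [6]. We are given an $n$-vertex graph with a vertex partition $V_1,\dots,V_k$, where $3\le k\le n$, and we seek a clique with one vertex in each part. Put $q=\lceil\log n\rceil$ and give the vertices distinct $q$-bit names. We write $v[t]$ for bit $t$ of the name of $v$. We may assume that there is an edge between every two parts. For each $i$, fix a permutation $\sigma_i$ of $[k]\setminus\{i\}$ consisting of a single cycle.

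The line is a concatenation of *blocks*, one for each unordered pair $\{i,j\}\subseteq[k]$. Each block consists of $2^{2q}$ *cells*. Label the cells of block $\{i,j\}$ with edges between $V_i$ and $V_j$, allowing repetitions, so that every such edge appears. Each cell has $k(k-1)q$ positions, indexed by the triples $(i,j,t)$ with $i,j\in[k]$, $i\ne j$ and $t\in[q]$. There are two kinds of jobs.

1. For every block and every $d\in[2q]$ there is a *selection job*. Its intervals are the $2^d$ parts obtained by cutting the block into equal pieces.
2. For every triple $(i,j,t)$ there is a *checking job*, whose intervals are single positions. It has position $(i,j,t)$ in each cell of block $\{i,j\}$ whose edge has an end $v\in V_i$ with $v[t]=1$. It also has position $(i,j,t)$ in each cell of block $\{i,\sigma_i(j)\}$ whose edge has an end $v\in V_i$ with $v[t]=0$.

Thus $N=2k(k-1)q$ and $L=n^{O(1)}$.

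Suppose that $v_1,\dots,v_k$ is a multicolored clique. In block $\{i,j\}$, mark a cell labeled $v_iv_j$. For each $d$, consider the part at depth $d-1$ that contains the marked cell, where depth $0$ is the whole block, and select its half that avoids this cell. These intervals are disjoint and leave the marked cell free. Place checking job $(i,j,t)$ in the marked cell of block $\{i,j\}$ if $v_i[t]=1$, and in the marked cell of block $\{i,\sigma_i(j)\}$ otherwise. Different checking jobs use different positions, so we have a solution.

Conversely, take a solution. In each block the selection jobs occupy exactly $\sum_{d=1}^{2q}2^{2q-d}=2^{2q}-1$ cells, so exactly one cell remains. Let $v_{ij}$ be the end in $V_i$ of the edge labeling the remaining cell of block $\{i,j\}$. Checking job $(i,j,t)$ must lie in a remaining cell. Hence $v_{ij}[t]=1$ or $v_{i\sigma_i(j)}[t]=0$, that is,
$$v_{ij}[t]\ge v_{i\sigma_i(j)}[t].$$
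Since $\sigma_i$ is a single cycle, all these inequalities are equalities. So $v_{ij}$ does not depend on $j$, and the resulting $k$ vertices form a clique.

Now run the assumed algorithm. If $\lambda(N)\ge k^2$, then $N/\lambda(N)\le2q$, and the running time is polynomial in $n$ with an exponent independent of $k$. Otherwise $N$ is bounded by a computable function of $k$. In both cases the running time is $f(k)n^{O(1)}$ for a computable $f$. ∎

## 4 W[1]-based Lower Bound for Treewidth

We now embed $N$ jobs in a graph of pathwidth $N^{1/2+o(1)}$. Section 4.1 describes the three tools of the construction, and Section 4.2 combines them.

### 4.1 Hubs, Barriers and Channels

**Hubs.** Our graph will have $h$ special vertices, called *hubs*. The first lemma lets us identify the branch sets of a $K_h$-model with the hubs.

**Lemma 2.** *Let $X$ be a set of $h$ vertices of a graph $G$. Suppose that $G-X$ is planar and that nine vertices of $X$ have no neighbor outside $X$. Then every branch set of every $K_h$-model in $G$ contains exactly one vertex of $X$.*

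*Proof.* Let $q$ be the number of branch sets that avoid $X$. They form a $K_q$-model in a planar graph, so $q\le4$. The other $h-q$ branch sets meet $X$. Since $|X|=h$, at most $q$ of them contain two or more vertices of $X$. Hence at least $h-2q\ge h-8$ vertices of $X$ are the only vertex of $X$ in some branch set.

One of the nine given vertices, say $d$, therefore has this property. Its branch set is connected and $d$ has no neighbor outside $X$, so this branch set is $\{d\}$. It touches no set that avoids $X$, and so $q=0$. The $h$ branch sets thus all meet $X$, each in exactly one vertex. ∎

**Barriers.** In the $p\times W$ grid, $(g,y)$ denotes the vertex in row $g$ and column $y$. A *barrier* is a path from the first column to the last. With $p-1$ disjoint barriers in place, at most one vertex per column is left over. The next lemma says that we can steer this vertex from row to row, but that no path can follow it.

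**Lemma 3.** *In the $p\times W$ grid the following hold.*

*(a) Let $\rho:[W]\to[p]$ satisfy $|\rho(y+1)-\rho(y)|\le1$ for all $y<W$. Then there are $p-1$ disjoint barriers that avoid every vertex $(\rho(y),y)$ with $y<W$ and $\rho(y+1)=\rho(y)$.*

*(b) Given any $p-1$ disjoint barriers, each column has at most one vertex outside them, and every path that avoids them lies in a single row.*

*Proof.* (a) In column $y$, let barrier $i\in[p-1]$ use $(i,y)$ if $i<\rho(y)$, and $(i+1,y)$ otherwise. These are all the vertices of the column except $(\rho(y),y)$. If $\rho(y+1)=\rho(y)$, every barrier continues horizontally to column $y+1$. Otherwise exactly one barrier changes row, namely $i=\min\{\rho(y),\rho(y+1)\}$. It must move from row $\rho(y+1)$ to the adjacent row $\rho(y)$, and we route it through the unused vertex $(\rho(y),y)$.

(b) Every barrier meets every column, which gives the first claim. A path that avoids the barriers therefore uses no vertical edge. ∎

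**Channels.** Each job will receive a row, which is its channel, and two hubs. We need to ensure that the two hubs of a job are not both used in any other row. This is the induced matching property of the graphs of Ruzsa and Szemerédi [21], whose construction we recall.

**Lemma 4.** *Given $N\ge1$, one can compute in time polynomial in $N$ an integer $p\ge2$ with*
$$N\le p^2\le 4N\cdot2^{c\sqrt{\log p}}$$
*and triples $(g_J,\alpha_J,\beta_J)\in[p]\times[2p]\times[3p]$, for $J\in[N]$, with the following properties.*

*(a) If $J\ne J'$ and $g_J=g_{J'}$, then $\alpha_J\ne\alpha_{J'}$ and $\beta_J\ne\beta_{J'}$.*

*(b) If $g_{J'}=g_{J''}$, $\alpha_{J'}=\alpha_J$ and $\beta_{J''}=\beta_J$, then $J'=J''=J$.*

*Proof.* Let $p\ge2$ be the least integer with $p|S_p|\ge N$. Then $p\le\max\{2,N\}$ and $N\le p^2$. If $p>2$, minimality gives $(p-1)^2<N\cdot2^{c\sqrt{\log p}}$, and we use $p^2\le4(p-1)^2$. If $p=2$, the upper bound on $p^2$ is immediate.

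Assign distinct pairs $(g_J,s_J)\in[p]\times S_p$ to the indices $J$, and set
$$\alpha_J=g_J+s_J,\qquad \beta_J=g_J+2s_J.$$
Distinct indices with the same $g_J$ have different $s_J$, which gives (a). For (b), write $g=g_{J'}=g_{J''}$. We have
$$g_J+s_J=g+s_{J'},\qquad g_J+2s_J=g+2s_{J''}.$$
Subtracting gives $s_J+s_{J'}=2s_{J''}$. Hence $s_J=s_{J'}=s_{J''}$, and then $g_J=g$. ∎

Taking $J'=J''$ in (b) shows that the pairs $(\alpha_J,\beta_J)$ are distinct.

### 4.2 Reduction for Treewidth

**Theorem 5.** *There is a constant $C$ with the following property. Let $w$ be any one of $\mathrm{tw}(G)$, $\mathrm{pw}(G)$ and $h$. If* HADWIGER NUMBER *can be solved in time*
$$2^{O\left(w^2/2^{C\sqrt{\log w}}\right)}\,n^{O(1)},$$
*then $\mathrm{FPT}=\mathrm{W}[1]$. This holds even if the algorithm only has to distinguish graphs that contain a subdivision of $K_h$ from graphs with no $K_h$ minor.*

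The hubs will form a clique with some edges removed, and each removed edge has to be replaced by a path through a grid. For $p-1$ of these edges the path must be a barrier. Each of the other removed edges represents a job. By Lemma 3 its path stays in one row, and by Lemma 4 this is the row of that job. The columns it occupies describe the selected interval. Only one vertex per column is available to all jobs together, so the selected intervals are disjoint.

**Construction.** Let $\mathcal I$ be an instance of INTERVAL SELECTION with jobs $J\in[N]$ on the line $[L]$. Apply Lemma 4, and build $G(\mathcal I)$ as follows.

1. Take the $p\times W$ grid, where $W=pL+1$. Position $x\in[L]$ corresponds to column $px$.
2. Add the hubs $a_1,\dots,a_{2p}$ and $b_1,\dots,b_{3p}$, the hubs $\ell_i,r_i$ for $i\in[p-1]$, and nine dummy hubs. Let $h=7p+7$ be the total number of hubs. For a job $J$, write $a(J)=a_{\alpha_J}$ and $b(J)=b_{\beta_J}$.
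3. Make every two hubs adjacent, except for the *missing pairs*. These are $\{\ell_i,r_i\}$ for $i\in[p-1]$ and $\{a(J),b(J)\}$ for $J\in[N]$.
4. Make each $\ell_i$ adjacent to the whole first column, and each $r_i$ adjacent to the whole last column.
5. For each job $J$, list its intervals from left to right as $[x_1,x_1'],[x_2,x_2'],\dots$. For odd $s$, connect $a(J)$ to $(g_J,px_s)$ and $b(J)$ to $(g_J,px_s')$. For even $s$, connect $b(J)$ to $(g_J,px_s)$ and $a(J)$ to $(g_J,px_s')$.

The alternation in step 5 ensures that the space between two intervals of a job cannot serve as an interval itself.

**Lemma 6.** *If $\mathcal I$ has a solution, then $G(\mathcal I)$ contains a subdivision of $K_h$.*

*Proof.* For each job $J$ with selected interval $[x,x']$, set $\rho(y)=g_J$ for $px\le y\le px'+1$. The range belonging to the next selected interval starts at column $px'+p$ or later. This leaves at least $p-1$ steps to pass from one row to another. So $\rho$ extends to a function $[W]\to[p]$ that changes by at most one per step.

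Take the $p-1$ barriers given by Lemma 3(a), and use barrier $i$ to connect $\ell_i$ to $r_i$. For each job $J$ with selected interval $[x,x']$, the barriers avoid the horizontal path from $(g_J,px)$ to $(g_J,px')$. By step 5, this path connects $a(J)$ to $b(J)$. The paths of different jobs lie in different columns.

All missing pairs are now connected by paths with pairwise disjoint interiors in the grid. Together with the edges between hubs, they form a subdivision of $K_h$. ∎

**Lemma 7.** *If $G(\mathcal I)$ has a $K_h$ minor, then $\mathcal I$ has a solution.*

*Proof.* Fix a $K_h$-model. The grid is planar and the dummy hubs have no neighbors in it. By Lemma 2, each hub $u$ lies in a branch set $B_u$ that contains no other hub.

For a missing pair $\{u,v\}$, the set $B_u\cup B_v$ is connected, so it contains a path from $u$ to $v$. Since $u$ and $v$ are nonadjacent, the interior of this path is a nonempty path in the grid from a neighbor of $u$ to a neighbor of $v$. Fix such an interior for every missing pair. If two missing pairs have no hub in common, their interiors lie in different branch sets and are disjoint.

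The interiors for the pairs $\{\ell_i,r_i\}$ are thus $p-1$ disjoint barriers. Let $Q_J$ be the interior for job $J$. It avoids the barriers, so by Lemma 3(b) it lies in one row $g$. One of its ends is adjacent to $a(J)$ and one is adjacent to $b(J)$. These two edges were added in step 5, for some jobs $J'$ and $J''$ with
$$g_{J'}=g_{J''}=g,\qquad a(J')=a(J),\qquad b(J'')=b(J).$$
By Lemma 4(b), $J'=J''=J$. Hence $g=g_J$, and both edges were added for $J$ itself.

Consider the sequence $x_1\le x_1'<x_2\le x_2'<\cdots$ of the endpoints of the intervals of $J$. Step 5 assigns hubs to its terms in the pattern $a,b,b,a,a,b,\dots$. The hub changes only in passing from some $x_s$ to $x_s'$. The columns of $Q_J$ form an interval that includes the column of a term assigned $a(J)$ and the column of a term assigned $b(J)$. They therefore include the columns of two consecutive terms with different hubs. So $Q_J$ meets every column from $px_s$ to $px_s'$, for some $s$. Select $[x_s,x_s']$ for $J$.

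Suppose that the intervals selected for distinct jobs $J$ and $J'$ intersect. Then $Q_J$ and $Q_{J'}$ meet a common column. By Lemma 3(b) they share a vertex, so $g_J=g_{J'}$. By Lemma 4(a), the two jobs have no hub in common. Then $Q_J$ and $Q_{J'}$ are disjoint, a contradiction. ∎

**Lemma 8.** *The graph $G=G(\mathcal I)$ can be built in time polynomial in $N+L$. Each of $\mathrm{tw}(G)$, $\mathrm{pw}(G)$ and $h$ lies between $p$ and $12p$.*

*Proof.* The running time follows from Lemma 4. The graph contains the $p\times p$ grid, so its treewidth is at least $p$. Sweeping the grid column by column gives a path decomposition of the grid of width $p$. Adding all hubs to every bag gives a path decomposition of $G$ of width $h+p=8p+7$. Finally, $p\le h\le 8p+7\le12p$, since $p\ge2$. ∎

*Proof of Theorem 5.* Let $C=c+1$. By Lemmas 6 and 7, the assumed algorithm decides $\mathcal I$ when run on $(G(\mathcal I),h)$. Lemmas 8 and 4 give
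$$\frac{w^2}{2^{C\sqrt{\log w}}}\le\frac{144p^2}{2^{(c+1)\sqrt{\log p}}}\le\frac{576N}{2^{\sqrt{\log p}}}\le\frac{576N}{2^{\sqrt{(\log N)/2}}}.$$
Theorem 1, applied with $\lambda(N)=2^{\sqrt{(\log N)/2}}$, now gives $\mathrm{FPT}=\mathrm{W}[1]$. ∎

For every $\epsilon>0$ we have $w^{2-\epsilon}=O(w^2/2^{C\sqrt{\log w}})$. So, unless $\mathrm{FPT}=\mathrm{W}[1]$, there is no $2^{O(w^{2-\epsilon})}n^{O(1)}$ algorithm either. Our reduction also constructs the path decomposition, so it does not help to supply one with the input.

## 5 Rank-Width and NP-Hardness

For treewidth, the hardness came from the number of pairs of branch sets. For rank-width it comes from the freedom to match the two halves of the branch sets across a simple cut.

**Theorem 9.** HADWIGER NUMBER *is NP-complete on graphs that have both rank-width at most two and clique-width at most four.*

We force most branch sets to consist of one vertex from each of two graphs. The model then superimposes these graphs, and the edges of the second must cover certain non-edges of the first. This use of a contracted matching, enforced by additional vertices, comes from the CROSS MATCHING reduction of Fomin et al. [8]. Here we make the non-edges a union of stars and the covering graph a union of bicliques. This is enough to express a packing problem, and it keeps the width constant.

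**Construction.** We reduce from 3-PARTITION, which is strongly NP-complete [9]. We are given positive integers $n_1,\dots,n_{3m}$ in unary, with sum $mB$. We must partition the indices into $m$ triples whose numbers each sum to $B$. Put $M=3m+mB$ and build $G$ as follows.

1. For each *item* $i\in[3m]$, create a vertex $r_i$ and a set $U_i$ of $n_i$ vertices. Let $R=\{r_1,\dots,r_{3m}\}$ and $U=\bigcup_iU_i$. Make $r_i$ adjacent to all of $U\setminus U_i$.
2. For each *bin* $j\in[m]$, create a set $R'_j$ of three vertices and a set $U'_j$ of $B$ vertices, with all edges between the two sets. Let $R'=\bigcup_jR'_j$ and $U'=\bigcup_jU'_j$.
3. Add all edges between $R$ and $R'$, and all edges between $U$ and $U'$.
4. Add a clique $Z\cup Z'$, where $|Z|=|Z'|=M+1$. Add all edges between $Z$ and $R\cup U$, and all edges between $Z'$ and $R'\cup U'$.

Note that $|R\cup U|=|R'\cup U'|=M$. We set $h=3M+2$.

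**Lemma 10.** *If the* 3-PARTITION *instance has a solution, then $G$ has a $K_h$ minor.*

*Proof.* Assign the triples to the bins. There is a bijection $f:R\cup U\to R'\cup U'$ such that $f(r_i)\in R'_j$ and $f(U_i)\subseteq U'_j$ whenever item $i$ is in bin $j$. As branch sets, take the $M$ edges $\{v,f(v)\}$ and the $2M+2$ singletons of $Z\cup Z'$.

The singletons touch all other branch sets by step 4. Two branch sets that both meet $R$, or both meet $U$, touch by step 3. It remains to consider $\{r_i,f(r_i)\}$ and $\{u,f(u)\}$ with $u\in U$. If $u\notin U_i$, then $r_iu$ is an edge. If $u\in U_i$, then $f(r_i)f(u)$ is an edge. ∎

**Lemma 11.** *If $G$ has a $K_h$ minor, then the* 3-PARTITION *instance has a solution.*

*Proof.* Fix a $K_h$-model. At most $2M$ branch sets meet $R\cup U\cup R'\cup U'$, and at most $M+1$ meet $Z'$. Since $h=3M+2$, some branch set is contained in $Z$. By symmetry, some branch set is contained in $Z'$.

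At least $M$ branch sets avoid $Z\cup Z'$. Each of them touches the two branch sets just found, so it meets both $R\cup U$ and $R'\cup U'$. These two sets have size $M$. Hence there are exactly $M$ such branch sets, and they have the form $\{v,f(v)\}$ for a bijection $f:R\cup U\to R'\cup U'$. Since branch sets are connected, $f(R)=R'$ and $f(U)=U'$.

Put item $i$ in the bin $j$ with $f(r_i)\in R'_j$. Each bin receives three items. For $u\in U_i$, none of $r_iu$, $r_if(u)$ and $f(r_i)u$ is an edge. The branch sets of $r_i$ and $u$ touch, so $f(r_i)f(u)$ is an edge, and therefore $f(u)\in U'_j$. The numbers in bin $j$ thus sum to at most $|U'_j|=B$. Their total over all bins is $mB$, so every bin has sum exactly $B$. ∎

**Lemma 12.** *The graph $G$ can be built in polynomial time. It has clique-width at most four and rank-width at most two.*

*Proof.* The running time is clear, since the numbers are in unary.

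For clique-width, add the items one at a time, keeping the earlier vertices of $R$ and $U$ labeled $1$ and $2$. Introduce $r_i$ with label $3$ and $U_i$ with label $4$. Then apply $\mathrm{Join}(3,2)$, $\mathrm{Join}(1,4)$, $\mathrm{Rename}(3,1)$ and $\mathrm{Rename}(4,2)$. Build each bin separately, with $R'_j$ labeled $3$ and $U'_j$ labeled $4$. Take the disjoint union of everything built so far, and apply $\mathrm{Join}(1,3)$, $\mathrm{Join}(2,4)$, $\mathrm{Rename}(2,1)$ and $\mathrm{Rename}(4,3)$. Finally, add separately built cliques $Z$ and $Z'$ with labels $2$ and $4$, and apply $\mathrm{Join}(2,4)$, $\mathrm{Join}(1,2)$ and $\mathrm{Join}(3,4)$.

For rank-width, give each of the sets $U_i,R'_j,U'_j,Z,Z'$ an arbitrary subtree. Combine these into one subtree per item and one per bin. Combine all the items, and separately all the bins, and then combine the two results. Lastly add $Z$ and then $Z'$. For a node $t$ other than the root, $V_t$ is one of the following:

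- a subset of one of the sets $U_i,R'_j,U'_j,Z,Z'$;
- a union of items, or a union of bins;
- the set $R\cup U\cup R'\cup U'$;
- the set $V(G)\setminus Z'$.

In each case the vertices of $V_t$ have at most two different neighborhoods outside $V_t$. So the decomposition has width at most two. ∎

*Proof of Theorem 9.* A $K_h$-model can be verified in polynomial time, so the problem is in NP. Hardness follows from Lemmas 10, 11 and 12. ∎

## 6 Algorithms

We now give the upper bounds that correspond to Sections 4 and 5. The first is known, and we recall it only for comparison.

### 6.1 Treewidth Algorithm

**Theorem 13** (from [1])**.** HADWIGER NUMBER *can be solved in time $2^{O(\mathrm{tw}^2)}n^{O(1)}$.*

*Proof.* Given a branch decomposition of $G$ of width $k$, the algorithm of [1] tests for any $h$-vertex minor in time $2^{O(k\log k)}h^{2k}2^{O(h^2)}n^{O(1)}$. A tree decomposition of width $k'\le2\,\mathrm{tw}+1$ can be found in time $2^{O(\mathrm{tw})}n$ [12]. It yields a branch decomposition of width at most $k'+1$ [19]. If $h>k'+1$ we reject, since treewidth is minor-monotone. Otherwise both $h$ and $k$ are $O(\mathrm{tw})$. ∎

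### 6.2 Rank-Width One Algorithm

Across a cut of rank one, any two branch sets that cross the cut automatically touch. We therefore never need to remember a pattern of adjacencies between branch sets, and it is enough to count sets of three kinds.

**Theorem 14.** HADWIGER NUMBER *can be solved in polynomial time on graphs of rank-width at most one.*

*Proof.* Compute a rank decomposition of width at most one. For a node $t$, let $A_t$ be the set of vertices of $V_t$ that have a neighbor outside $V_t$. They all have the same neighborhood outside $V_t$.

A *partial model* at $t$ is a family of disjoint nonempty subsets of $V_t$, each marked *open* or *closed*, that satisfies two conditions.

- **(P1)** Every closed set is connected. Every component of an open set meets $A_t$.
- **(P2)** Every closed set touches every other closed set. A closed set disjoint from $A_t$ also touches every open set.

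A closed set is *active* if it meets $A_t$, and *inactive* otherwise. The *kind* of a set is open, active or inactive. The *signature* of a partial model gives the number of sets of each kind. We compute the signatures of all partial models at every node. There are $O(n^3)$ possible signatures, and the leaves are handled directly. At the root $A_t$ is empty, so there are no open sets and the partial models are exactly the clique models.

Let $t$ be an internal node, and call its children $1$ and $2$. The set $A_t\cap V_i$ is either empty or equal to $A_i$. We call child $i$ *exposed* if this set is nonempty. Every edge between $V_1$ and $V_2$ has its ends in $A_1$ and $A_2$. If there is such an edge, then all edges between $A_1$ and $A_2$ are present, and we call $t$ *joined*.

*Restricting a partial model.* Let $\mathcal M$ be a partial model at $t$. Let $\mathcal M_i$ consist of the nonempty *traces* $D\cap V_i$, for $D\in\mathcal M$. Mark a trace closed exactly when $D$ is closed and contained in $V_i$. We claim that $\mathcal M_i$ is a partial model at $i$.

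Closed traces are connected and pairwise touch. Suppose that a component $K$ of an open trace $D\cap V_i$ avoids $A_i$. Then $K$ is a component of $D$ that avoids $A_t$. By (P1), $D$ is closed and $D=K$, so the trace is closed, a contradiction. Finally, a closed trace that avoids $A_i$ also avoids $A_t$. It therefore touches every other member of $\mathcal M$, necessarily by an edge inside $V_i$. This proves the claim.

Consequently, every partial model at $t$ arises by a *merge* of partial models $\mathcal M_1$ and $\mathcal M_2$ at the children. In a merge we choose disjoint pairs, each consisting of an open set of $\mathcal M_1$ and an open set of $\mathcal M_2$. We replace each pair by its *union*, which we mark open or closed. All other sets are *inherited* with their marks.

*Checking a merge.* The *type* of a set in a merge consists of its mark and the kinds of its traces in the two children, where a trace may be absent. We show that the multiset of types determines whether the merge is a partial model and, if it is, its signature.

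A set meets $A_t$ exactly when it has an open or active trace in an exposed child. Condition (P1) also depends only on the type:

- An inherited closed set always satisfies it.
- An inherited open set satisfies it exactly when its child is exposed.
- A closed union satisfies it exactly when $t$ is joined.
- If $t$ is joined, an open union satisfies it exactly when some child is exposed. If $t$ is not joined, it does so exactly when both children are exposed.

Assume now that (P1) holds. The types determine which pairs of sets are required by (P2) to touch. Let $F,D$ be such a pair, with $F$ closed. Up to exchanging the children, there are three cases.

1. *$F$ is a union.* Then $t$ is joined, and $F$ meets both $A_1$ and $A_2$. So $F$ touches $D$ if $D$ meets $A_1\cup A_2$. Otherwise $D$ is an inactive set of some $\mathcal M_i$, and it touches the open trace $F\cap V_i$ by (P2) for $\mathcal M_i$. The two sets always touch.

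2. *$F$ is inherited from $\mathcal M_1$, and $D$ avoids $V_1$.* The sets touch exactly when $t$ is joined, $F$ is active in $\mathcal M_1$, and $D$ is open or active in $\mathcal M_2$. This depends only on the types.

3. *$F$ is inherited from $\mathcal M_1$, and $D$ meets $V_1$.* The sets touch by (P2) for $\mathcal M_1$, unless $F$ is active in $\mathcal M_1$ and $D\cap V_1$ is open. Consider this remaining situation. If $D$ is a union and $t$ is joined, then $D$ meets $A_2$ and touches $F$. Otherwise, by the list above, $D$ is open and child $1$ is exposed. Then $F$ meets $A_t$, so (P2) does not require $F$ and $D$ to touch, contrary to their choice. Hence the two sets always touch.

The multiset of types is determined by the signatures of $\mathcal M_1$ and $\mathcal M_2$ together with the numbers of open and closed unions. We enumerate the $O(n^8)$ possibilities, test each as described, and record the signatures of the valid merges. This gives exactly the signatures at $t$. We accept if the root has a signature with $h$ sets. ∎

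## 7 Conclusions – Open Problems

Unless $\mathrm{FPT}=\mathrm{W}[1]$, the optimal dependence of HADWIGER NUMBER on treewidth is $2^{\mathrm{tw}^{2-o(1)}}$, and the problem becomes NP-hard exactly when rank-width reaches two. Three questions remain.

First, can the problem be solved in time $2^{o(\mathrm{tw}^2)}n^{O(1)}$? Our construction cannot exclude this, because by the theorem of Ruzsa and Szemerédi [21] (see [16] for a short proof via the removal lemma), any family as in Lemma 4 has $N=o(p^2)$. Second, for the parameter $h$ on general graphs, a large gap remains between our lower bound and the doubly exponential algorithm of [4]. Third, the problem is polynomial-time solvable for clique-width two and NP-complete for clique-width four. What is its complexity for clique-width three?

## References

[1] I. Adler, F. Dorn, F. V. Fomin, I. Sau, D. M. Thilikos. Faster parameterized algorithms for minor containment. *Theoretical Computer Science* 412, 2011.

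[2] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proceedings of the National Academy of Sciences* 32, 1946.

[3] H. L. Bodlaender, S. Thomassé, A. Yeo. Kernel bounds for disjoint cycles and disjoint paths. *Theoretical Computer Science* 412, 2011.

[4] D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902, 2026.

[5] B. Courcelle, S. Olariu. Upper bounds to the clique width of graphs. *Discrete Applied Mathematics* 101, 2000.

[6] M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh. *Parameterized Algorithms*. Springer, 2015.

[7] D. Eppstein. Finding large clique minors is hard. *Journal of Graph Algorithms and Applications* 13, 2009.

[8] F. V. Fomin, D. Lokshtanov, I. Mihajlin, S. Saurabh, M. Zehavi. Computation of Hadwiger number and related contraction problems: tight lower bounds. arXiv:2004.11621, 2020.

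[9] M. R. Garey, D. S. Johnson. *Computers and Intractability*. Freeman, 1979.

[10] P. A. Golovach, P. Heggernes, P. van 't Hof, C. Paul. Hadwiger number of graphs with small chordality. arXiv:1406.3812, 2014.

[11] P. Hliněný, S. Oum. Finding branch-decompositions and rank-decompositions. *SIAM Journal on Computing* 38, 2008.

[12] T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. *FOCS*, 2021.

[13] MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

[14] H. Molter. Running-time lower bounds under FPT ≠ W[1]. arXiv:2611.26080, 2026.

[15] I. Muzi, M. P. O'Brien, F. Reidl, B. D. Sullivan. Being even slightly shallow makes life hard. arXiv:1705.06796, 2017.

[16] Y. Zhao. *Graph Theory and Additive Combinatorics*. Cambridge University Press, 2023.

[17] S. Oum. Rank-width and vertex-minors. *Journal of Combinatorial Theory, Series B* 95, 2005.

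[18] S. Oum, P. Seymour. Approximating clique-width and branch-width. *Journal of Combinatorial Theory, Series B* 96, 2006.

[19] N. Robertson, P. D. Seymour. Graph minors X: Obstructions to tree-decomposition. *Journal of Combinatorial Theory, Series B* 52, 1991.

[20] N. Robertson, P. D. Seymour. Graph minors XIII: The disjoint paths problem. *Journal of Combinatorial Theory, Series B* 63, 1995.

[21] I. Z. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. *Colloquia Mathematica Societatis János Bolyai* 18, 1978.

[22] F. C. R. Spieksma. On the approximability of an interval scheduling problem. *Journal of Scheduling* 2, 1999.
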